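\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\fin}{\mathrm{in}}
\newcommand{\fout}{\mathrm{out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{An optimal randomized algorithm and matching lower bounds\\ for classic online bin packing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the best asymptotic competitive ratio of randomized algorithms for online bin packing is a computable number, and we design a polynomial time algorithm whose ratio is exactly this number. No assumption is made on the item sizes. We identify a family of lower bound constructions, which combine branching with batches generated by a random binary search, and we show that this family is complete: an explicit number of batches suffices to come within $\eps$ of the true ratio. For deterministic algorithms and integer sizes, we compute the supremum of the optimal ratios over all bin capacities, and we attain it up to $\eps$ with an additive term that is polylogarithmic in the capacity.
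\end{abstract}

\section{Introduction}
In online bin packing, items with sizes in $(0,1]$ arrive one at a time. Each item must be put into a bin of capacity $1$ before the next one is revealed, and the cost is the number of bins used.

Let $A(I)$ be the cost of an algorithm $A$ on an input $I$, and let $\OPT(I)$ be the optimal offline cost. The asymptotic competitive ratio of $A$ is the upper limit of $\E A(I)/\OPT(I)$ as $\OPT(I)$ grows. As usual, the input may depend on the algorithm but not on its random choices. We denote by $\rho$ the infimum of this ratio over all randomized online algorithms.

Upper bounds have been improved for fifty years, from $1.7$ for First Fit \cite{JDUGG} through a series of harmonic type algorithms \cite{LL,Seiden,HvS} to the value $1.57829$ of Balogh, B\'ek\'esi, D\'osa, Epstein, and Levin \cite{AH}. A recent preprint \cite{Martin} reports $1.57822$ after tuning their parameters. All these algorithms are deterministic.

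Lower bounds rose from $1.5$ \cite{Yao} to $1.536$ \cite{Brown,Liang}, $1.5401$ \cite{Vliet}, and $1.5403$ \cite{BBG}. These proofs use fixed batches of identical items, and arguments of this kind extend to randomized algorithms (see Chandra \cite{Chandra}). Balogh et al.\ \cite{LB} then proved a lower bound of $1.54278$ for deterministic algorithms. They used two further tools: branching between several continuations of the input, and sizes that are chosen adaptively.

None of these works tells us whether its methods can reach the optimal ratio, even with unlimited computation. The known statements of this kind are negative, and concern particular frameworks \cite{HvS,Martin}. For some other online problems there are procedures that approximate the optimal ratio to any accuracy. They were introduced for scheduling by G\"unther et al.\ \cite{GMMW} (see also \cite{MW}), and they are known for bin stretching with a given number of bins \cite{LCB1,LCB2}. The closest result is that of Chen, Ye, and Zhang \cite{CYZ}, who obtain nearly optimal algorithms for bin packing with integer sizes and a given capacity $B$. In these settings the sizes form a finite set, or can be rounded to a discrete one. In classic bin packing an arbitrarily small change of the sizes can double the optimal cost, and the construction of \cite{LB} uses a precision that grows with the number of items.

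\paragraph{New features of our work.}
We prove the following results.
\begin{itemize}
\item The number $\rho$ can be computed to any given accuracy. Lower bound constructions of one specific form, with $2^{O(1/\eps^3)}$ batches, prove a bound of $\rho-\eps$ (Theorem \ref{thm:main}).
\item There is a polynomial time randomized algorithm of expected cost $\rho\cdot\OPT+o(\OPT)$ (Theorem \ref{thm:alg}).
\item Let $\rho^\circ$ be the supremum over $B$ of the optimal deterministic ratio for sizes that are multiples of $1/B$. This number is computable too, and $\rho^\circ\le\rho$. A deterministic algorithm has cost $(\rho^\circ+\eps)\OPT+(\log 2B)^{O_\eps(1)}$ (Theorem \ref{thm:det}).
\end{itemize}
The computations are far too slow to produce new digits of $\rho$. We also do not determine the deterministic ratio for unrestricted sizes.

The algorithm is simple. It splits the input at random into short inputs, and packs each of them by an optimal strategy of a finite game. This gives upper bounds that converge to $\rho$, but says nothing about how close they are. The difficulty is in the converse: a hard distribution on $n$ items has to be turned into arbitrarily long hard inputs. Replacing each item by many copies need not preserve hardness. Items with a common size are all on the same side of any future threshold, while items with nearly equal sizes can be on different sides, in a way that the algorithm cannot predict.

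Our batches keep one such hidden bit per item, and we prove that one bit is enough. The bits are produced by a binary search, as in the adaptive constructions of \cite{BCKK,CC,LB}. Here the search is driven by coin tosses, in the manner of the binary separation problem of Boyar et al.\ \cite{BKLL}. We also use linear grouping \cite{FL}, and the idea that a random sample estimates the optimal cost \cite{BBS,BF}. The existence of a construction with a given number of batches will be a statement about real numbers, to which the following theorem of Tarski \cite{Tarski} and Collins \cite{Collins} applies.

\begin{theorem}\label{thm:tarski}
The truth of a first order sentence over the ordered field of real numbers, with rational coefficients, can be decided in time doubly exponential in its length.
\end{theorem}

We also use Fourier--Motzkin elimination in the following form. For every finite set $\F$ of affine functions of $y_1,\ldots,y_r$, there is a finite set of affine functions of $y_1,\ldots,y_{r-1}$ whose signs determine which sign vectors of $\F$ occur as $y_r$ varies. It consists of the members of $\F$ that do not involve $y_r$, and the differences between the roots of the others.

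Throughout, $k\ge 2$ is an integer, $R\in[1,2]$ is rational, and $\rho_k$ is the analogue of $\rho$ for inputs with sizes in $(\frac1k,1]$. Such inputs satisfy $|I|\le k\cdot\OPT(I)$. Constants in $O(\cdot)$ are absolute, except for a dependence shown by subscripts.

\section{Bounds on the optimal costs}
We regard an input as a measure on sizes in which every item has mass $1$. For a finitely supported measure $\mu$, let $\LP(\mu)$ be the value of the configuration linear program. This is the least total weight of feasible bins that cover every size $x$ at least $\mu(x)$ times. It is homogeneous in $\mu$, and $\LP(I)\le\OPT(I)$. We need three standard facts. First,
\begin{equation}\label{eq:dom}
\mbox{if $\mu([x,1])\le\nu([x,1])+D$ for all $x$, then $\LP(\mu)\le \LP(\nu)+D$.}
\end{equation}
Indeed, the top mass $D$ of $\mu$ can be packed separately, and the rest fits into the places of $\nu$. The same holds for $\OPT$. Second, rounding up a basic solution gives $\OPT(I)\le\LP(I)+Q$ if $I$ has $Q$ distinct sizes. Third, rounding up within groups of $\lceil\sqrt{|I|}\rceil$ consecutive items in sorted order gives $\OPT(I)\le \LP(I)+O(\sqrt{|I|})$.

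\begin{lemma}\label{lem:sample}
Let $\mu_1,\ldots,\mu_T$ be random measures and $\nu_1,\ldots,\nu_T$ fixed measures on a finite set of sizes, all of mass at most $1$. If $\E[\mu_i\mid\mu_1,\ldots,\mu_{i-1}]\le\nu_i$ for all $i$, then $\E\,\LP(\sum_i\mu_i)\le\LP(\sum_i\nu_i)+O(T^{2/3})$.
\end{lemma}
\begin{proof}
Let $\mu$ and $\nu$ be the two sums. A tail is the set of all sizes above some value. Choose $O(T^{1/3})$ tails such that every tail is contained in a chosen one whose $\nu$-measure is larger by at most $T^{2/3}$. On a fixed tail, $\mu-\nu$ is bounded from above by a sum of martingale differences whose second moment is at most $T$. The expected maximum of the absolute values of these sums is $O(\sqrt{T^{1/3}\cdot T})$. Apply (\ref{eq:dom}).
\end{proof}

\begin{lemma}\label{lem:small}
Let $k$ be a square and $\eps=1/\sqrt k$. Any input $I$ can be converted online into an input $I'$ with sizes above $\frac1k$, such that a packing of $I'$ gives one of $I$, and $\OPT(I')\le\OPT(I)/(1-\eps)^2+2$. Hence $\rho_k\le\rho\le\rho_k/(1-\eps)^2$.
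\end{lemma}
\begin{proof}
Pack the items of size at most $\eps^2$ by Next Fit into containers of capacity $\eps$. Present each container as an item of size $\eps$ when it is opened. The total size of $I'$ is at most $\OPT(I)/(1-\eps)+\eps$. Add the containers greedily to an optimal packing of the other items. If a new bin is needed, then all bins but one are filled to at least $1-\eps$.
\end{proof}

From now on, sizes are above $\frac1k$ unless stated otherwise.

\section{The algorithm}
Let
$$V_n=\inf_A\ \sup_{|I|\le n}\ \bigl(\E A(I)-R\cdot\OPT(I)\bigr),$$
where $A$ ranges over randomized online algorithms. We have $0\le V_n\le n$.

\begin{lemma}\label{lem:finite}
Given $k,R,n$, one can compute $V_n$ and an algorithm that attains it using a bounded number of operations per item. There is also a finitely supported distribution on inputs with at most $n$ items, on which every online algorithm satisfies $\E[A(I)-R\cdot\OPT(I)]\ge V_n$. The sizes in each of these inputs are distinct and lie in $(\frac1k,1)$.
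\end{lemma}
\begin{proof}
For $t=n,\ldots,1$ use elimination to construct a finite set of rational affine functions of $x_1,\ldots,x_t$. Their signs should determine whether the sizes are legal, which subsets fit into a bin, and which sign vectors can occur at step $t+1$. Build a finite tree of rational inputs by giving each node one child for every legal sign vector that can occur next. Any input can be mapped online to a path of the tree with the same sign vectors, and therefore with the same feasible subsets. Thus $V_n$ is the value of the finite zero-sum game in which one player picks a node and the other picks a deterministic online algorithm for the tree. Linear programming gives optimal mixed strategies for both players. Finally, subtract a sufficiently small multiple of $t$ from the $t$th size of every input. This makes the sizes distinct and preserves the feasible subsets.
\end{proof}

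\begin{lemma}\label{lem:amp}
Given $k,R,n$ and an integer $m\ge1$, one can construct a randomized algorithm that uses a bounded number of operations per item and satisfies, for inputs of any length,
$$\E A(I)\le \Bigl(R+O\Bigl(\frac km+k2^m\Bigl(\frac{V_n}n+n^{-1/3}\Bigr)\Bigr)\Bigr)\OPT(I)+O(n).$$
\end{lemma}
\begin{proof}
Choose $r$ uniformly from $\{1,\ldots,m\}$. Divide the input into phases that end after $2^{r+jm}$ items, for $j\ge0$. In a phase that is to end after $N$ items, run $K=\lceil N/n\rceil$ new copies of the algorithm of Lemma \ref{lem:finite}, each with its own bins. Distribute each block of $K$ consecutive items among the copies by an independent uniform cyclic shift.

Let $t=|I|$. Each power of two ends a phase with probability at most $\frac1m$. So the expected number of items before the last phase is at most $2t/m$, which bounds their cost. In the last phase $K\le 2^mt/n+1$. By Lemma \ref{lem:sample}, the expected optimal cost of the input of one copy is at most $\OPT(I)/K+O(n^{2/3})$. This phase therefore has expected cost at most $R\cdot\OPT(I)+K(V_n+O(n^{2/3}))$. It remains to use $t\le k\cdot\OPT(I)$.
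\end{proof}

If $R>\rho_k$, then the sequence $V_n$ is bounded, so these algorithms approach $\rho_k$. Since the tree in Lemma \ref{lem:finite} is rational, this also shows that $\rho_k$ and $\rho$ are the same for rational and for real sizes.

\section{The input}
Our lower bound constructions are the winning strategies of an adversary in a game against a {\it packer}. The game has $T$ rounds and real parameters $\lambda_i,\Lambda_i\ge1$ for $1\le i\le T$. Round $i$ stands for a batch of mass $1$. Every item of the batch has a sign in $\{0,1\}$, which is revealed after it is packed. With probability $q_i$ the sign is $1$ and the size is in $[b_i,v_i]$. Otherwise the sign is $0$ and the size is in $[u_i,a_i]$.

A {\it pattern} is a sequence of at most $k$ pairs $(j,\sigma)$, each consisting of a round and a sign, in which the rounds are nondecreasing. It describes the contents of a bin. Let $p\le(2T+1)^k$ be the number of patterns. Round $i$ has four steps.
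\begin{enumerate}
\item The adversary chooses $q_i\in[0,1]$, sizes $\frac1k\le u_i<v_i\le1$, and numbers $c$ and $d\ne0$ such that $c+d$ and $c+\lambda_i\Lambda_id$ lie in $[u_i,v_i]$. The {\it direction} of the round is {\it rising} if $d>0$ and {\it falling} if $d<0$.
\item The packer chooses $e$ in the closed interval between $d$ and $\Lambda_id$.
\item The adversary chooses $a_i<b_i$ in the closed interval between $c+e$ and $c+\lambda_ie$.
\item The packer chooses a probability vector $f_i$ on the patterns of length below $k$ that use only rounds up to $i$. Here $f_i(P)$ is the mass of items added to bins of pattern $P$.
\end{enumerate}
The adversary may base its choices on all earlier moves, and this is the branching.

\paragraph{The outcome of the game.}
In a given pattern, all entries of round $j$ are {\it charged} the same size. This size is $b_j$ if the round is rising and at least one of these entries has sign $1$, or if it is falling and all of them have sign $1$. Otherwise it is $u_j$. A pattern is {\it overfull} if its charged sizes sum to more than $1$.

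Let $\fout_i(P)=\sum_{j\le i}f_j(P)$. If $P$ is obtained from $P'$ by appending $(j,\sigma)$ with $j\le i$, let $\fin_i(P)$ be $q_jf_j(P')$ for $\sigma=1$ and $(1-q_j)f_j(P')$ for $\sigma=0$. For other patterns let $\fin_i(P)=0$. Define
$$\cost_i=\fout_i(\emptyset)+k\sum_{P\ne\emptyset}\bigl(\fout_i(P)-\fin_i(P)\bigr)^++k\sum_{P\ \mathrm{overfull}}\fin_i(P).$$
The first term counts new bins. The others are penalties for using bins that do not exist and for overfilling bins. Let $\mu_i$ be the measure with mass $1-q_j$ at $a_j$ and mass $q_j$ at $v_j$, for every $j\le i$. The adversary wins if
$$\cost_i>R\cdot\LP(\mu_i)+1$$
for some $i$, and otherwise the packer wins. Let $S(k,R,T)$ be the statement
$$\exists\lambda_T\ \forall\Lambda_T\ \exists\lambda_{T-1}\ \forall\Lambda_{T-1}\cdots\exists\lambda_1\ \forall\Lambda_1:\ \mbox{the adversary has a winning strategy.}$$
Each move is a tuple of real numbers, and the linear programs have at most $(2T+1)^k$ configurations. Hence this is a first order sentence over the reals, whose length is polynomial in $(2T+1)^k$ and the length of $R$.

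\begin{lemma}\label{lem:sound}
If $S(k,R,T)$ is true, then $\rho_k\ge R+\frac1T$.
\end{lemma}
\begin{proof}
Fix a randomized algorithm $A$ and a large integer $N$. For $i=T,\ldots,1$, take $\lambda_i$ from the sentence and let $\Lambda_i=(2k\lambda_i)^{2^N}$. We play as the packer against a winning strategy, and produce $N$ items in each round.

After step 1, let $e_j=(2k\lambda_i)^jd$ for $0\le j<2^N$. {\it Slot} $j$ is the interval between $c+e_j$ and $c+\lambda_ie_j$. Slots $j$ and $j+1$ are separated by the point $c+k\lambda_ie_j$, which is in $(u_i,v_i)$. Repeat the following $N$ times. Present the point that separates the remaining slots into two equal halves as an item. Give it sign $1$ with probability $q_i$, independently. If the sign is $1$, keep the slots below the item, and otherwise keep those above it. One slot remains at the end.

Let $F(P)$ be the number of items of this batch that $A$ adds to a bin whose current pattern is $P$, and let $F_1(P)$ count those of sign $1$. A sign is independent of the way its item is packed, so $\E(F_1(P)-q_iF(P))^2\le N$. We can therefore fix the signs of the batch so that
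\begin{equation}\label{eq:signs}
\sum_P\E\,|F_1(P)-q_iF(P)|\le p\sqrt N,
\end{equation}
where now only the choices of $A$ are random. Play the value $e_j$ of the remaining slot in step 2, and $f_i(P)=\E F(P)/N$ in step 4.

Items of sign $0$ lie in $[u_i,a_i]$, and those of sign $1$ lie in $[b_i,v_i]$. In a rising round all items exceed $c$, and those of sign $1$ are at least $c+k\lambda_ie_j\ge c+k(b_i-c)$. Thus at most $k$ such items, one of which has sign $1$, have average size at least $b_i$. It follows that the total size in a bin is at least its total charged size, so no overfull pattern occurs.

Take $i$ with $\cost_i>R\cdot\LP(\mu_i)+1$, and let $I$ consist of the first $i$ batches. This is a fixed input. A nonempty pattern is extended at most as many times as it is created. By (\ref{eq:signs}), both penalties are $O_{k,T}(N^{-1/2})$, while $\E A(I)=N\cdot\fout_i(\emptyset)$. By (\ref{eq:signs}) again, the number of items of sign $1$ in batch $j$ is within $p\sqrt N$ of $q_jN$. Rounding the sizes up to $a_j$ and $v_j$ gives $\OPT(I)\le N\cdot\LP(\mu_i)+O_{k,T}(\sqrt N)$. So $\E A(I)\ge R\cdot\OPT(I)+N-O_{k,T}(\sqrt N)$, where $N/k\le\OPT(I)\le TN$.
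\end{proof}

\section{An analysis using simulation}\label{sec:sim}
In this section we assume that $S(k,R,T)$ is false, where $T$ is a cube, and we let $\eta=T^{-1/3}$. We show that $V_n=O(k\eta n)$ for infinitely many $n$. To do so we design an algorithm for the distribution of Lemma \ref{lem:finite}. It cuts the input into pieces that behave like batches, and gives them at random to many copies of a winning strategy of the packer. This algorithm serves only for the proof, and it may know the distribution.

\paragraph{The parameters of the game.}
A position is {\it safe} if the packer has a winning strategy from it.

\begin{lemma}\label{lem:sep}
Fix $\lambda_j,\Lambda_j$ for $j>i$. There is a finite set $\F_i$ of affine functions of $(u_j,a_j,b_j,v_j)_{j\le i}$ such that the safety of a position after step 3 of round $i$ is determined by the signs of these functions, the directions, and the values $q_j$ and $f_j$ chosen so far.
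\end{lemma}
\begin{proof}
Call the variables $u,v,c,d,e,a,b$ of all rounds size variables, and treat the directions as additional binary variables. Consider conditions that depend on the size variables only through the signs of finitely many affine functions, and on the other variables in any way. Legality of a move is such a condition. So is the outcome, because sizes affect it only through the sets of overfull patterns and of feasible configurations. These conditions are closed under Boolean operations and under quantification of the other variables. By elimination, they are closed under quantification of size variables as well. Finally, the rest of the game does not involve the numbers $c,d,e,\lambda_j,\Lambda_j$ of rounds $j\le i$.
\end{proof}

We choose the parameters for $i=T,\ldots,1$. Add $a_i-u_i$ and $v_i-b_i$ to $\F_i$. Write each member of $\F_i$ as $\alpha a_i+\beta b_i+\gamma$, where $\gamma$ collects all other terms. Take $\kappa_i\ge1$ such that all nonzero values of $|\alpha|$, $|\beta|$, $|\alpha+\beta|$ lie in $[1/\kappa_i,\kappa_i]$. Let $\lambda_i=3\kappa_i^2$, take $\Lambda_i$ from the negation of $S(k,R,T)$, and let $H_i=\lceil2\lambda_i\Lambda_i\rceil$. With these parameters the initial position is safe.

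\paragraph{Admissible intervals.}
Fix the sizes of the rounds before $i$, as well as $u=u_i$ and $v=v_i$, and omit the index $i$. Each $F\in\F$ is now a function $F(a,b)=\alpha a+\beta b+\gamma$. Let $Z_0$ be the set of points $-\gamma/(\alpha+\beta)$ over all $F$ with $\alpha+\beta\ne0$. It contains $u$ and $v$. Let
$$Z_1=\Bigl\{z+\frac{j\,|F(z,z)|}{2H}\ :\ z\in Z_0,\ F\in\F,\ j\in\mathbb Z,\ |j|\le2H^2\Bigr\}\supseteq Z_0 .$$
An interval $[a,b]$ with $u<a<b<v$ is {\it admissible} for a direction if there is a legal choice of $c,d$ of that direction with the following property. For every $e$ in step 2, the adversary has a reply $(a',b')$ at which each $F\in\F$ has the same sign as at $(a,b)$.

Suppose that the position before round $i$ is safe and $[a,b]$ is admissible. For any $q_i$, the packer has a safe reply $e$ to this choice of $c,d$. By Lemma \ref{lem:sep}, the position with $(a_i,b_i)=(a,b)$ is then safe too, and so some vector $f_i$ keeps it safe. In this sense the packer can answer every admissible interval.

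\begin{lemma}\label{lem:adm}
Let $u<a<b<v$.
\begin{enumerate}
\item[(a)] If $[a,b]$ is at distance at least $H(b-a)$ from $Z_0$, then it is admissible for rising.
\item[(b)] Assume that the open interval $(a,b)$ is disjoint from $Z_1$, and let $z\in Z_0$. If $z<a$ and $b-z\ge\lambda(a-z)$, then $[a,b]$ is admissible for rising. If $z>b$ and $z-a\ge\lambda(z-b)$, then it is admissible for falling.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $c=a$ and $d=b-a$. This is legal as $v\in Z_0$. Reply to $e$ with $a'=a+e$ and $b'=a'+d$. A function with $\alpha+\beta=0$ keeps its value. Any other function equals $(\alpha+\beta)(a'-z)+\beta d$ for some $z\in Z_0$. For all $a'\in[a,a+\Lambda d]$, the first term has constant sign and absolute value at least $(H-\Lambda)d/\kappa>|\beta|d$.

(b) The two claims are mirror images, so we prove the first. Let $y=a-z$ and $Y=b-z$. Take $c=z$ and $d=y$, and reply to $e$ with $(z+e,z+\lambda e)$. Both $(a,b)$ and the replies have the form $(z+y',z+Y')$ with $y'\ge y$ and $\lambda y'\le Y'\le\Lambda Y$. At such a point
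$$F=\alpha y'+\beta Y'+F(z,z).$$
Since $(a,b)$ avoids $Z_1$, either $y\ge H|F(z,z)|$ or $Y-y\le|F(z,z)|/(2H)$. In the second case $|F(z,z)|\ge HY>2\kappa\Lambda Y$, and $F$ has the sign of $F(z,z)$. In the first case $|F(z,z)|\le y'/H$. Then $F$ has the sign of $\beta$ if $\beta\ne0$, because $\lambda/\kappa>\kappa+1$. It has the sign of $\alpha$ if $\beta=0\ne\alpha$, because $H>\kappa$. Otherwise it is constant. Thus all signs are preserved. Applying this to the function $v-b$ and to $e=\Lambda d$ shows that $c,d$ are legal.
\end{proof}

\paragraph{Groups and cells.}
Fix an integer $g\ge k$ with $p(k/g)^{1/k}\le\eta$. We use five numbers
$$D\gg D'\gg\ell\gg\Delta\gg D'',$$
each of the form $n/M$ for an integer $M$ that does not depend on $n$. Given $D$, the others are chosen in this order. Each $M$ is sufficiently large in terms of the previous ones, $k$, $T$, $g$, and the sets and parameters chosen above. We point out each requirement when it is used. We also require that $K=n/(T\ell)$ is an integer. The candidates for $D$ are $D_0=n$ and $D_{j+1}=D_j''$, and we use the first $g/\eta^2$ of them. Let $n$ be a sufficiently large multiple of $g$ and of all the denominators.

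Let $I=(x_1,x_2,\ldots)$ be drawn from the distribution of Lemma \ref{lem:finite}. For the analysis, choose {\it thresholds} $\frac1k=\theta_0<\theta_1<\cdots<\theta_{g'}=1$, where $g'\le g$, which depend on $I$ and differ from its sizes. They are chosen so that each {\it group} $(\theta_{r-1},\theta_r)$ contains at most $n/g$ items.

The algorithm maintains a partition of $(\frac1k,1)$ into open intervals. Initially there is one interval, and whenever an interval contains $2D+1$ of the items seen so far, it is split at their median. The {\it cell} of an item is the interval that contains it when it arrives. It contains at most $2D$ earlier items, and at most $2n/D$ cells ever exist. {\it Fine cells} are defined by a separate process of the same kind, with $D'$ in place of $D$.

An item $x_t$ is {\it deep} if, for some threshold $\theta$ in its cell, more than $2D''$ earlier items lie between $x_t$ and $\theta$. The number of these items is then in $(2D'',2D]$, and these ranges are disjoint for different candidates $D_j$. Hence an item is deep for at most $g$ candidates. We fix a candidate $D$ for which the expected number of deep items is at most $\eta^2n$.

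\paragraph{Signs and classes.}
Divide the input into {\it blocks} of $\Delta$ consecutive items. When a block ends (or the input does), each of its items $x_t$ picks a {\it partner} uniformly among the later items of the block that have the same cell. Its sign is $\sigma_t=1$ if the partner is smaller than $x_t$. It is $\sigma_t=0$ if the partner is larger or does not exist. Let $\pi_t=\Pr[\sigma_t=1\mid x_1,\ldots,x_t]$, where the probability is over the rest of the input and the partner. This number is known when $x_t$ arrives.

A {\it class} consists of numbers $q,u,a,b,v$ and a direction. A {\it history} is a sequence of classes, one per round, in which each interval $[a,b]$ is admissible for its direction given the earlier ones. As noted above, we can assign vectors $f_i$ to all histories, round after round, so that all positions are safe. In particular, a history of length $i$ satisfies
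\begin{equation}\label{eq:safe}
\cost_i\le R\cdot\LP(\mu_i)+1.
\end{equation}

Given a history $h$ of length $i-1$, we define the class of an arriving item $x=x_t$. Let $q$ be $\pi_t$ rounded down to a multiple of $\eta$, and let $(u,v)$ be the cell of the item. These determine $Z_0$ and $Z_1$. Let $Z$ consist of $Z_1$ and the points $z\pm\iota$ for $z\in Z_0$. Here $\iota>0$ is smaller than every nonzero distance between a point of $Z_0$ and a size in the support of the distribution.

If $x\in Z$, use a fixed interval that is admissible for rising, which exists by Lemma \ref{lem:adm}(a). Otherwise, remove $Z$ from the fine cell of $x$, and let $(a^\circ,b^\circ)$ be the component that contains $x$. By the choice of $\iota$, its closure avoids $Z_0$. Let $z^-<a^\circ$ and $z^+>b^\circ$ be the nearest points of $Z_0$, and let $a^*=z^+-(z^+-a^\circ)/k$. Apply the first relevant rule.
\begin{itemize}
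\item If $b^\circ-z^-\ge\lambda(a^\circ-z^-)$, the class is rising with $[a,b]=[a^\circ,b^\circ]$.
\item If $x>a^*$ and $z^+-a^*\ge\lambda(z^+-b^\circ)$, the class is falling with $[a,b]=[a^*,b^\circ]$.
\item Otherwise, divide $[a^\circ,b^\circ]$ into $\lceil(H+1)k\lambda\rceil$ equal parts. The class is rising, and $[a,b]$ is a part that contains $x$.
\end{itemize}
In the first two cases the interval is admissible by Lemma \ref{lem:adm}(b). In the third case, the failure of the first two conditions shows that $x$ is at distance at least $(b^\circ-a^\circ)/(k\lambda)$ from both $z^-$ and $z^+$. So Lemma \ref{lem:adm}(a) applies. In all three cases $a\le x\le b$.

On any one input, the number of histories that can be formed in this way is at most a constant $C$. This constant depends on $n/D$ and $n/D'$, but not on $\ell$ or otherwise on $n$.

\paragraph{The packing.}
Divide the input into at most $T$ {\it epochs} of $K\ell$ consecutive items. There are $K$ {\it copies}, each with its own bins. At the start of epoch $i$ every copy has a history of length $i-1$. Let $K_h$ be the number of copies with history $h$. Assign the $K\ell$ positions of the epoch to histories uniformly at random, subject to $h$ receiving $K_h\ell$ positions. Independently, put the copies of each history in a uniformly random order.

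An arriving item is classified using the history of its position. The items with a common history and class are cut, in order of arrival, into {\it pieces} of $\ell$ items. When a piece is started, it is given to the next copy of its history, and the class is appended to the history of that copy. If no copy remains, the items of the piece are packed into separate bins. For a fixed input, and conditioned on the earlier epochs,
\begin{equation}\label{eq:prob}
\mbox{an item goes to a given copy with probability at most $\frac{K_h}K\cdot\frac1{K_h}=\frac1K$.}
\end{equation}

A copy packs its $i$th piece as follows. It rounds the numbers $\ell f_i(P)$ up or down to integers with sum $\ell$. It {\it directs} this many consecutive items of the piece to each pattern $P$, taking the patterns in order of nondecreasing length. Items are collected in {\it virtual bins}, which are labeled by patterns. An item directed to $\emptyset$ opens a {\it regular} virtual bin. An item directed to $P\ne\emptyset$ joins an available virtual bin with label $P$, and if there is none, it opens an {\it irregular} one. In all cases the virtual bin is unavailable until the end of the block. Its label then becomes $P$ with $(i,\sigma_t)$ appended.

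Each virtual bin has one real bin, and an item that does not fit there is packed alone. Thus a virtual bin costs $1$ if its total size is at most $1$, and it costs at most $k$ in any case.

\paragraph{Bad items and exceptional bins.}
An item $x=x_t$ is {\it bad} if one of the following holds, where $u,b,v$ refer to its class.
\begin{enumerate}
\item[(i)] $x\in Z$.
\item[(ii)] $\sigma_t=0$ and $(u,x)$ contains a threshold, or $\sigma_t=1$ and $(x,v)$ contains a threshold.
\item[(iii)] The class is falling and $(x,\hat x)$ contains a threshold, where $\hat x=b-(b-x)/k$.
\end{enumerate}

\begin{lemma}\label{lem:bad}
The expected number of bad items is $O(\eta n)$.
\end{lemma}
\begin{proof}
Fix the input. We start with (ii). Consider the $N$ items of one block that have a given cell, and assume that $N'$ of them are deep. If one of the $N$ items satisfies (ii) and has a partner, then it lies between its partner and a threshold of the cell. For a partner that is not deep there are at most $4D''$ such earlier items, as we see by looking at the two extreme thresholds of the cell. Hence at most $N(N'+4D'')$ pairs of an item and a partner lead to (ii). All but $\eta N+1$ items have at least $\eta N$ possible partners. The expected number of items satisfying (ii) is therefore at most $\eta N+1+(N'+4D'')/\eta$. Sum this over at most $(n/\Delta)(2n/D)$ blocks and cells, and take the expectation over the input. The result is $O(\eta n)$ if $D''/n$ is small enough.

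Next fix a history, and consider an item $x$ that is not deep and would satisfy (iii) for this history, with a threshold $\theta$. This threshold is in the cell of $x$. Write $z=z^+$. We have $x<\theta<\hat x\le z-(z-x)/k$, so $x$ belongs to the interval
$$W=\bigl(z-k(z-\theta),\ \theta\bigr).$$
From $x>a^*$ we get $z-a^\circ>k(z-x)>k(z-\theta)$. So the part of $W$ below $x$ lies in the fine cell of $x$, and it contains at most $2D'$ earlier items. The part above $x$ contains at most $2D''$ earlier items. Thus $x$ is among the first $5D'$ items in $W$. In epoch $i$ there are at most $(2n/D)|\F_i|g$ choices of a cell, $z$, and $\theta$. If $D'/n$ is small enough, there are at most $\eta n/T$ such items $x$.

For a fixed history, the number of items that would satisfy (i) is bounded independently of $n$, since the sizes are distinct. Given the earlier epochs, all positions of an epoch have the same distribution of histories. Averaging over it and summing over the epochs completes the proof.
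\end{proof}

A virtual bin is {\it exceptional} if it is regular, it has no bad item, and its label is not overfull, but its total size exceeds $1$. From here on, virtual bins and their labels are considered at the end of the last complete epoch, using the signs of all their items.

\begin{lemma}\label{lem:exc}
The expected number of exceptional bins is at most $\eta n$.
\end{lemma}
\begin{proof}
Fix the input, a copy, and a pattern $P$ that involves $s$ rounds, with $m_j$ entries of round $j$. Let $N$ be the number of exceptional bins of this copy with label $P$. Define $r_j$ by requiring that the size charged in $P$ for round $j$ lies in $[\theta_{r_j-1},\theta_{r_j})$. We claim that in each of the $N$ bins, some item of round $j$ belongs to group $r_j$, and the items of round $j$ have total size at most $m_j\theta_{r_j}$.
\begin{itemize}
\item If all these items have sign $0$, the charged size is $u_j$. They are all in group $r_j$, since (ii) fails.
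\item If the charged size is $b_j$, one item $x$ has sign $1$. It is in group $r_j$, since $x\le b_j<v_j$ and (ii) fails. All the items are at most $b_j$.
\item In the remaining case the round is falling, the charged size is $u_j$, and one item $x$ has sign $0$. It is in group $r_j$. The total size is at most $x+(m_j-1)b_j\le m_j\hat x$, and $\hat x\le\theta_{r_j}$ since (iii) fails.
\end{itemize}
So if $N>0$, the vector $(r_j)$ satisfies
\begin{equation}\label{eq:amb}
\sum_j m_j\theta_{r_j-1}\le1<\sum_jm_j\theta_{r_j}.
\end{equation}
Moreover, the copy holds at least $N^s$ tuples of items, one from each of the $s$ epochs, whose groups satisfy (\ref{eq:amb}).

Two vectors that differ by a nonzero multiple of $(1,\ldots,1)$ cannot both satisfy (\ref{eq:amb}). Hence at most $sg^{s-1}$ vectors satisfy it, and they correspond to at most $sn^s/g$ tuples of the input. By (\ref{eq:prob}), each such tuple goes to our copy with probability at most $K^{-s}$. Therefore
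$$\E N\le(\E N^s)^{1/s}\le\frac nK\Bigl(\frac sg\Bigr)^{1/s}\le\frac nK\Bigl(\frac kg\Bigr)^{1/k}\le\frac{\eta n}{pK}.$$
Sum over the patterns and the copies.
\end{proof}

\paragraph{Calculating the total cost.}

\begin{lemma}\label{lem:complete}
Let $m\ge k$ be an integer and $T=2^{6m}$. If $S(k,R,T)$ is false, then $\rho_k\le R+O(k/m)$.
\end{lemma}
\begin{proof}
Let $\tau$ be the number of complete epochs. The later items cost at most $n/T\le\eta n$, and we ignore them. In a complete epoch, history $h$ receives $K_h\ell$ items and has at most one incomplete piece per class. So every copy receives a piece. In total, at most $C$ pieces have no copy and at most $C$ copies receive an incomplete piece. These pieces and copies cost at most $2CT\ell$, which is at most $\eta n$ if $\ell/n$ is small enough. Call the other copies {\it full}.

For a given copy, let $X_{i,P}=\sum(\sigma_t-\pi_t)$, summed over the items that it directs to $P$ in round $i$. Whether $x_t$ is such an item depends only on $x_1,\ldots,x_t$ and on the random assignments and orders. Given these and the signs of earlier blocks, $\sigma_t$ has mean $\pi_t$. So the contributions of distinct blocks are orthogonal. The square of the contribution of one block is at most $\Delta$ times its number of terms, and hence $\E X_{i,P}^2\le\Delta\ell$. We require $\Delta\le\eta^2\ell/p^2$. Then $X=\sum_{i,P}|X_{i,P}|$ has expectation at most $\eta T\ell$.

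Consider a full copy. Let $\Out(P)$ be the number of items directed to $P$, and let $\In(P)$ be the number of times that the label $P$ is created. Each $\pi_t$ is within $\eta$ of the value $q$ of its class, and $p\le\eta\ell$ for large $n$. Therefore
$$\sum_P|\Out(P)-\ell\cdot\fout_\tau(P)|+\sum_P|\In(P)-\ell\cdot\fin_\tau(P)|=O(X+\eta T\ell).$$
Since shorter patterns are served first, all items that create a label $P$ arrive before any item is directed to $P$. At that moment at most $\Delta$ of their virtual bins are unavailable. So at most $(\Out(P)-\In(P))^++\Delta$ irregular bins are opened for $P$. A regular bin costs $1$ unless it has a bad item, has an overfull label, or is exceptional. Let $Y$ be the total number of bad items and exceptional bins of the copy. Using (\ref{eq:safe}), its cost is at most
\begin{equation}\label{eq:copy}
\ell\cdot\cost_\tau+O(k)(X+Y+\eta T\ell)\le R\ell\cdot\LP(\mu_\tau)+O(k)(X+Y+\eta T\ell).
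\end{equation}

Let $J^+$ consist of the items of the copy, each rounded up to the top of its group. Consider an item of round $i$ that is not bad. It is rounded to at least $a_i$, and if its sign is $1$, to at least $v_i$. By (\ref{eq:dom}),
$$\ell\cdot\LP(\mu_\tau)\le\LP(J^+)+O(X+Y+\eta T\ell).$$
Rounding the entire input in this way increases its $\LP$ value by at most $n/g\le\eta n$. For a fixed input and any copy, (\ref{eq:prob}) allows us to apply Lemma \ref{lem:sample} to the rounded pieces, scaled by $1/\ell$. This gives
$$\E\,\LP(J^+)\le\frac{\OPT(I)+\eta n}K+O(\eta T\ell).$$

Now sum (\ref{eq:copy}) over the full copies. By $KT\ell=n$ and Lemmas \ref{lem:bad} and \ref{lem:exc}, we get $\E[A(I)-R\cdot\OPT(I)]\le O(k\eta n)$. Hence $V_n=O(k\eta n)$ for infinitely many $n$. As $\eta=2^{-2m}$, Lemma \ref{lem:amp} gives $\rho_k\le R+O(k/m+k^22^{-m})=R+O(k/m)$.
\end{proof}

\section{The optimal competitive ratio}

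\begin{theorem}\label{thm:main}
Let $1/\eps\ge2$ be an integer, $k=1/\eps^2$, and $T=2^{6/\eps^3}$. Let $R$ be the smallest number in $\{1,1+\eps,\ldots,2\}$ for which $S(k,R,T)$ is false. Then
$$R-\eps\le\rho\le R+O(\eps).$$
In particular, $\rho$ can be computed within an additive error of $\eps$ in time that is triply exponential in a polynomial of $1/\eps$.
\end{theorem}
\begin{proof}
We have $1\le\rho_k\le2$. By Lemma \ref{lem:sound}, the number $R$ exists and $R-\eps\le\rho_k\le\rho$. The upper bound follows from Lemma \ref{lem:complete} with $m=1/\eps^3$ and from Lemma \ref{lem:small}. The sentences have length $2^{O(1/\eps^5)}$, and they are decided by Theorem \ref{thm:tarski}. Rescaling $\eps$ gives the last claim.
\end{proof}

\begin{theorem}\label{thm:alg}
There is a randomized online algorithm for sizes in $(0,1]$ whose expected cost is at most $\rho\cdot\OPT(I)+o(\OPT(I))$. It packs the $t$th item using $O(\log 2t)$ arithmetic operations, comparisons, and draws of random integers.
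\end{theorem}
\begin{proof}
For each $j\ge1$ we can construct an algorithm $A_j$ and a number $C_j$ with $\E A_j(I)\le(\rho+\frac1j)\OPT(I)+C_j$, such that $A_j$ uses at most $C_j$ operations per item. To do so, use Theorem \ref{thm:main} to find a rational $R\le2$ slightly above $\rho$, and choose a large square $k$ and then a large $m$. Since $V_n$ is bounded, Lemma \ref{lem:finite} lets us search for $n$ that makes $V_n/n+n^{-1/3}$ small enough. Then apply Lemmas \ref{lem:amp} and \ref{lem:small}.

Run these constructions in the background, one step per item. Let $\tau_j\ge C_j$ be integers that also bound the number of steps needed to construct $A_1,\ldots,A_j$, with $\tau_{j+1}\ge\tau_j+j$. Choose $U_j$ uniformly from $\{\tau_j+1,\ldots,\tau_j+j\}$. Start with Next Fit, and switch to $A_j$, with new bins, once the total size of the input exceeds $2^{U_j}$. By then more than $2^{\tau_j}$ items have arrived. So $A_j$ is ready, and the bound on the number of operations holds.

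Consider an input of large total size $s$, and recall that $s\le\OPT(I)\le2s+1$. Let $J$ be the index of the last switch. It tends to infinity with $s$, uniformly in the random choices. Given the numbers $U_j$, the items before the last switch have expected cost $O(2^{U_J}+\log^2s)$. The remaining items have expected cost at most $(\rho+\frac1J)\OPT(I)+O(\log s)$. Finally,
$$\E\,2^{U_J}\le\sum_{i<\log_2s}2^i\cdot\Pr[i\in\{U_1,U_2,\ldots\}]=o(s),$$
because the probability tends to $0$ as $i$ grows.
\end{proof}

\section{Deterministic algorithms for integer sizes}
For sizes of bounded precision, branching alone is a complete method. In the {\it plain game}, steps 1--3 are replaced by a choice of one size $x_i\in(\frac1k,1]$ by the adversary. We set $u_i=a_i=b_i=v_i=x_i$ and $q_i=0$. The winner can again be found by Theorem \ref{thm:tarski}.

\begin{lemma}\label{lem:plain}
Let $T=2^{6m}$. If the adversary wins the plain game, then for some $B$ no algorithm, even a randomized one, has ratio below $R+\frac1T$ for multiples of $1/B$. If the packer wins, then a deterministic algorithm packs every input with $Q$ distinct sizes, which are not known in advance, into at most $(R+O(k/m))\OPT(I)+O_{k,m}(Q^{2T+2})$ bins.
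\end{lemma}
\begin{proof}
Lemma \ref{lem:sep} holds for the plain game, with rational functions. Given rational earlier sizes, finitely many rational values of $x_i$ represent all sign vectors. So a winning adversary needs only finitely many rational sizes. Let $B$ be a common denominator, and argue as in Lemma \ref{lem:sound} with batches of $N$ identical items.

Suppose that the packer wins, and let $\eta=T^{-1/3}$. First consider inputs of at most $n=TK^2$ items. Use the packing of Section \ref{sec:sim} with $\ell=K$, where the class of an item is its size and all signs are immediately known to be $0$. The orders of the copies are fixed, and the $j$th item of each size in an epoch gets the history that copy $j\bmod K$ had at the start of the epoch. A copy that has no piece when the epoch ends receives an empty piece of some size that occurred.

Let $\nu_i(x)$ be the fraction of items of size $x$ in a complete epoch $i$. The number of pieces with history $h$ and size $x$ is within $2$ of $K_h\nu_i(x)$. So the number of copies that extend $h$ by $x$ is $K_h\nu_i(x)\pm O(Q)$. By induction, the number of copies with history $(x_1,\ldots,x_i)$ is $K\prod_j\nu_j(x_j)\pm O(TQ)$. Thus, up to $O(TQ^{T+1})$ copies, the final histories are distributed as independent samples from the epochs. Also, only $O(TQ^T)$ pieces are incomplete or have no copy. A full copy costs at most $\ell(R\cdot\LP(\mu_\tau)+1)+O(kpT)$. By Lemma \ref{lem:sample}, the total cost is at most
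$$R\cdot\OPT(I)+O(\eta n)+O_{k,m}(Q^{T+1}\sqrt n)\le R\cdot\OPT(I)+O(\eta n)+O_{k,m}(Q^{2T+2}).$$

For an unknown length $t$, deal the items of each size cyclically into $m$ streams. Each stream has at most $t/m+Q$ items and optimal cost at most $\OPT(I)/m+2Q$. End the phases of stream $r$ after $2^{r+jm}$ of its items. Pack each phase as above, with the least $n=TK^2$ that is at least its endpoint. The endpoints of different streams are distinct powers of two, so all items before the last phases cost at most $2(t/m+Q)$. The last phases together cost at most $R\cdot\OPT(I)+O(2^m\eta t)+O_{k,m}(Q^{2T+2})$. The claim follows, as $2^m\eta=2^{-m}$ and $t\le k\cdot\OPT(I)$.
\end{proof}

\begin{theorem}\label{thm:det}
The number $\rho^\circ$ is computable, and $\rho^\circ\le\rho$. For every $\eps>0$ there is a deterministic online algorithm which, given $B\ge2$, packs any input whose sizes are multiples of $1/B$ in $(0,1]$ into at most $(\rho^\circ+\eps)\OPT(I)+(\log_2 2B)^{O_\eps(1)}$ bins.
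\end{theorem}
\begin{proof}
Take $\eps,k,T$ as in Theorem \ref{thm:main} and $m=1/\eps^3$. Let $R$ be the smallest number in $\{1,1+\eps,\ldots,2\}$ for which the packer wins the plain game. By Lemma \ref{lem:plain}, it exists, and both $\rho^\circ$ and $\rho$ are at least $R-\eps$. It suffices to achieve ratio $R+O(\eps)$ with the stated additive term.

Apply Lemma \ref{lem:small}, after which the sizes are multiples of $\eps/B$. Put these sizes, in sorted order, at the leaves of a binary tree of depth $L=\lceil\log_2(B/\eps)\rceil$. Assign the $t$th item to the first node on the path from the root to its size that is a leaf or has received fewer than $t/(mL)$ items. Round the item up to the largest size below that node.

After $t$ items, an inner node has at most $t/(mL)+1$ items. The inner nodes whose items can be rounded across a given point lie on one path. By (\ref{eq:dom}), the optimal cost grows by at most $t/m+L$, which is a fraction $\eps$ of it plus $L$. A child of a node is used at a time in $[2^j,2^{j+1})$ only if that node has at least $2^j/(mL)$ items. There are at most $2mL$ such nodes for each $j$, so the rounded input has $Q=O(mL\log 2t)$ distinct sizes. Pack it using Lemma \ref{lem:plain}. The additive term is $O_\eps(L^{4T+4}+\log^{4T+4}2t)$, and its second part is at most $t/m+O_\eps(1)$.
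\end{proof}

\begin{remark}
Let $\rho_{\rm det}$ be the optimal deterministic ratio for unrestricted sizes. Then $\rho^\circ\le\rho\le\rho_{\rm det}$, and we do not know whether either inequality is strict. By Theorem \ref{thm:det}, a lower bound above $\rho^\circ$ requires sizes whose common denominator has $\OPT^{\Omega(1)}$ bits. Our proof does not show that $\rho_{\rm det}$ is computable. An adaptive adversary, such as that of \cite{LB}, can correlate the sizes of items with the copies that receive them, and then Lemma \ref{lem:sample} does not apply.
\end{remark}

\end{document}
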